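\documentclass{amsart}

\usepackage{amsmath,amsthm}
\usepackage{amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{algo}[thm]{Algorithm}
\numberwithin{equation}{section}

\def\xb{{\mathbf x}}
\def\yb{{\mathbf y}}
\def\kb{{\mathbf k}}
\def\CA{{\mathcal A}}
\def\CC{{\mathcal C}}
\def\CE{{\mathcal E}}
\def\CG{{\mathcal G}}
\def\CH{{\mathcal H}}
\def\CO{{\mathcal O}}
\def\CR{{\mathcal R}}
\def\NN{{\mathbb N}}
\def\RR{{\mathbb R}}
\def\TT{{\mathbb T}}
\def\ZZ{{\mathbb Z}}
\def\dist{\operatorname{dist}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Sets of views for attenuated Radon projections]
{Sets of Views for Reconstruction from Attenuated Radon Projections}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
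A function on the unit disk is determined by its ordinary Radon projections
in any infinite set of directions. This is shown to fail for attenuated Radon
projections, and the sets of directions that do suffice are characterized: a
set $E$ determines every source under every smooth attenuation if and only if
$\int \log \dist(\theta,E)\,d\theta=-\infty$. When the condition holds, an
algorithm based on attenuated ridge polynomials converges in $L^2$, even for
attenuations with jumps. When it fails, every smooth nonnegative attenuation
has an arbitrarily small smooth perturbation under which each disk supports a
nonzero smooth source that is invisible from all directions in $E$.
\end{abstract}

\maketitle

\section{Introduction}

Emission tomography produces an image of a source of radiation inside a body
that absorbs part of the radiation on its way out. Let the source $f$ and the
attenuation coefficient $a$ be functions on the closed unit disk $B^2$,
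extended by zero, and write $\xb=(x,y)$. For $\theta\in\TT=\RR/2\pi\ZZ$ let
$e_\theta=(\cos\theta,\sin\theta)$ and $e_\theta^\perp=(-\sin\theta,\cos\theta)$.
The attenuated Radon projection in the direction $\theta$, also called a view, is
\begin{equation}\label{eq:R}
 \CR_\theta^a(f;t):=\int_\RR \big(f e^{-\alpha_\theta}\big)(te_\theta^\perp+se_\theta)\,ds,
 \qquad \alpha_\theta(\xb):=\int_0^\infty a(\xb+se_\theta)\,ds .
\end{equation}
For $a=0$ it is the ordinary Radon projection $\CR_\theta(f;t)$. A scanner
records only a discrete set of views, so a basic question is which sets of
views allow $f$ to be reconstructed.

Without attenuation the answer is classical: every infinite set of views
determines $f$, and no finite set does; see Smith, Solmon and Wagner \cite{SSW}.
Indeed, $n+1$ views, no two of them parallel, determine the $n$-th partial sum
of the orthogonal polynomial expansion of $f$. This is the basis of the OPED
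algorithm \cite{X}. Xu, Tischenko and Hoeschen \cite{XTH} extended the algorithm
to the case that $e^{-\alpha_\theta}$ is replaced by
$(1-x^2-y^2)^{\mu-1/2}$, a weight that does not depend on $\theta$. For a
general attenuation, the complete set of views determines $f$ by the work of
Arbuzov, Bukhgeim and Kazantsev \cite{ABK} and of Novikov \cite{No}; see also
\cite{N2} and the survey \cite{F}. For incomplete sets of views, the best result
known to us goes back to \cite{No}: an arc of directions, or any set of positive
length, is enough. This leaves undecided the sets whose closure is an infinite
set of length zero.

In the present paper we give a necessary and sufficient condition. It is
expressed by the entropy of a nonempty set $E\subset\TT$,
\begin{equation}\label{eq:entropy}
  \CE(E):=\int_\TT \log\frac{\pi}{\dist(\theta,E)}\,d\theta .
\end{equation}
The entropy is infinite if $\ol E$ has positive length. Otherwise it equals
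$\sum_j\ell_j\log(2\pi e/\ell_j)$, where $\ell_j$ are the lengths of the gaps
of $\ol E$. Our main result, Theorem \ref{thm:main}, states that {\it the views
in $E$ determine every source under every smooth attenuation if and only if
$\CE(E)=\infty$.} In particular, infinitely many views need not determine the
source. The countable set $\{1/\log\nu:\nu\ge2\}$ is always enough, whereas
$\{1/\nu:\nu\ge1\}$ is not, and neither is the uncountable ternary Cantor set.

Both halves are proved in a stronger form. If the entropy of the finite sets of
views in use tends to infinity, then a simple algorithm converges for every
$f\in L^2(B^2)$, under any bounded real attenuation with a small amount of
smoothness in $L^2$. For $a=0$ it produces the partial sums of \cite{X,XTH}. If
$\CE(E)<\infty$, then uniqueness fails for a dense set of smooth positive
attenuations, and the invisible sources can be placed in any disk, however small.

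Closed sets of finite entropy are the Beurling--Carleson sets. They are the
boundary zero sets of holomorphic functions that are H\"older continuous, or
smooth, in the closed disk \cite{Be,C,TW}. The sufficiency of $\CE(E)=\infty$
comes from combining the easy half of this fact with the holomorphic integrating
factor of \cite{ABK,No,N2}. The main work is the necessity. Invisible sources
were constructed by Boman \cite{Bo} for a smooth positive weight in place of
$e^{-\alpha_\theta}$; see also \cite{GN}. There the weight is adjusted on each
line separately, which is impossible in \eqref{eq:R}, since one function $a$
of two variables produces the weights in all directions. We instead cancel
errors by products of rapidly oscillating waves, as in Nash's iteration
\cite{Na} and in convex integration \cite{DS}. One wave of each pair is added to
$a$ and the other to $f$. Their interaction yields a Cauchy integral over the
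gaps of $E$. When the entropy is finite, an outer function shows that all errors
can be written as such integrals; this use of outer functions is in the spirit
of Carleman's formula and of Khrushchev \cite{K}.

The paper has three further sections. Uniqueness and the reconstruction
algorithm are treated in Section 2. The invisible sources are constructed in
Section 3. The characterization is stated in Section 4, together with examples.

\section{Reconstruction and Approximation on the unit disk}

We call $a$ {\it admissible} if it is real, bounded, supported in $B^2$, and
\begin{equation}\label{eq:adm}
  \|a(\cdot+\yb)-a\|_{L^2(\RR^2)}\le c\,|\yb|^\sigma
  \qquad\hbox{for some } 0<\sigma\le1 .
\end{equation}
Real smooth functions on $B^2$ are admissible, and so are bounded real functions
of bounded variation. Constants in this section may depend on $a$.

Let $H^\infty$ be the space of bounded functions on $\TT$ whose Fourier
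coefficients of negative index vanish, identified with the bounded holomorphic
functions of $|\zeta|<1$. If $F\in H^\infty$ and $|F|\le1$, then the
Poisson--Jensen inequality \cite[Chapt. II]{G} gives
\begin{equation}\label{eq:jensen}
 \log|F(\zeta)|\le\frac{1-|\zeta|}{1+|\zeta|}\,\frac1{2\pi}
   \int_\TT\log|F|\,d\theta,\qquad |\zeta|<1 .
\end{equation}

\subsection{Attenuated Radon transforms and their moments}

Let $\CH$ be the Hilbert transform, the convolution with
$\mathrm{p.v.}\,1/(\pi t)$. Following \cite{No,N2}, we put
$$
 h_\theta:=\tfrac12(I-i\CH)\CR_\theta a,\qquad
 \varphi(\xb,\theta):=-\alpha_\theta(\xb)+h_\theta(\xb\cdot e_\theta^\perp).
$$
For smooth $a$ the properties of $\varphi$ are well known. We need them for
admissible $a$.

\begin{lem}\label{lem:phi}
If $a$ is admissible, then $|\Re\varphi|\le\|a\|_\infty$,
$$
 \|\varphi(\cdot,\theta)-\varphi(\cdot,\theta')\|_{L^2(B^2)}\le c\,|\theta-\theta'|^\sigma,
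$$
and $e^{\pm\varphi(\xb,\cdot)}\in H^\infty$ for almost every $\xb\in B^2$.
\end{lem}

\begin{proof}
The first bound follows from
$\Re\varphi=\frac12\big(\int_{-\infty}^0-\int_0^\infty\big)a(\xb+se_\theta)\,ds$.
Write $\varphi=\varphi_a$, which is linear in $a$. Since $\CH$ is bounded on
$L^2$, we have $\|\varphi_a(\cdot,\theta)\|_{L^2(B^2)}\le c\|a\|_2$ for all $a$
supported in $2B^2$. The map $a\mapsto\varphi_a$ commutes with translations and
rotations. Hence, for smooth $a$ supported in $2B^2$,
$$
 \partial_\theta\varphi_a=\varphi_{x\partial_ya-y\partial_xa}
    -x\varphi_{\partial_ya}+y\varphi_{\partial_xa},\qquad
 \|\partial_\theta\varphi_a(\cdot,\theta)\|_{L^2(B^2)}\le c\|\nabla a\|_2 .
$$
By \eqref{eq:adm}, the mollification $a_\varepsilon$ of an admissible $a$ at a
scale $\varepsilon\le1$ satisfies $\|a-a_\varepsilon\|_2\le c\varepsilon^\sigma$
and $\|\nabla a_\varepsilon\|_2\le c\varepsilon^{\sigma-1}$. The choice
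$\varepsilon=|\theta-\theta'|$ proves the second bound.

Identify $\RR^2$ with the complex plane. For $a\in C_c^\infty$ the function
$$
 \Phi(\zeta)=\frac{\zeta}{\pi}\int\frac{a(\xb-w)}{w-\zeta^2\bar w}\,dA(w)
$$
is holomorphic in $|\zeta|<1$. Setting $\zeta=re^{i\theta}$ and
$w=(s+it)e^{i\theta}$ gives
$$
 \Phi(re^{i\theta})=\frac r\pi\iint
  \frac{a(\xb-se_\theta-te_\theta^\perp)}{(1-r^2)s+i(1+r^2)t}\,dt\,ds .
$$
By the Plemelj formula in $t$, this converges boundedly to
$\varphi_a(\xb,\theta)$ as $r\to1$. Thus $\varphi_a(\xb,\cdot)$ has no Fourier
coefficients of negative index. For admissible $a$ the same is true for almost
every $\xb$, since $\varphi_{a_\varepsilon}\to\varphi_a$ in
$L^2(B^2\times\TT)$. The holomorphic extension of $\varphi(\xb,\cdot)$ is its
Poisson integral, so it has bounded real part. This proves the last assertion.
\end{proof}

For $f\in L^2(B^2)$ and $k=0,1,\ldots$ we consider the moments
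\begin{equation}\label{eq:Fk}
 F_k(f;\theta):=(2ie^{i\theta})^k\int_{-1}^1\CR_\theta^a(f;t)\,e^{h_\theta(t)}\,t^k\,dt .
\end{equation}
The last assertion of the next lemma is the known injectivity of the transform
with complete data. We include a short proof, which follows the idea of \cite{ABK}.

\begin{lem}\label{lem:moments}
Let $a$ be admissible. Then $F_k(f;\cdot)\in H^\infty$,
$$
 |F_k(f;\theta)|\le c_k\|f\|_2,\qquad
 |F_k(f;\theta)-F_k(f;\theta')|\le c_k\|f\|_2\,|\theta-\theta'|^\sigma .
$$
If $F_k(f;\cdot)=0$ for every $k$, then $f=0$.
\end{lem}

\begin{proof}
With $z=x+iy$ we have $z-e^{2i\theta}\bar z=2ie^{i\theta}\,\xb\cdot e_\theta^\perp$,
so that
$$
 F_k(f;\theta)=\int_{B^2}f(\xb)\,e^{\varphi(\xb,\theta)}(z-e^{2i\theta}\bar z)^k\,d\xb .
$$
The exponential function is Lipschitz on vertical strips, so the first
assertions follow from Lemma \ref{lem:phi}.

If all $F_k$ vanish, then $\CR_\theta^af=0$ for all $\theta$. Since $a$ is real,
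we may assume that $f$ is real. The real function
$$
 u(\xb,\theta)=e^{\alpha_\theta(\xb)}\int_{-\infty}^0
   \big(fe^{-\alpha_\theta}\big)(\xb+se_\theta)\,ds
$$
vanishes for $\xb\notin B^2$ and belongs to $L^2(\RR^2\times\TT)$. So does
$v=e^\varphi u$, and $e_\theta\cdot\nabla v=fe^\varphi$. Write
$v=\sum v_n(\xb)e^{in\theta}$ and
$e_\theta\cdot\nabla=e^{i\theta}\partial_z+e^{-i\theta}\partial_{\bar z}$. By
Lemma \ref{lem:phi}, $\partial_zv_{n-1}+\partial_{\bar z}v_{n+1}=0$ for $n<0$.
The symbols of $\partial_z$ and $\partial_{\bar z}$ have the same modulus, whence
$\|v_{n-1}\|_2=\|v_{n+1}\|_2$ for $n<0$. As $\sum\|v_n\|_2^2<\infty$, we get
$v_n=0$ for $n\le0$. Therefore $u=e^{-\varphi}v$ has only Fourier coefficients of
positive index. Being real, it is zero. Hence $v=0$ and $f=0$.
\end{proof}

\begin{thm}\label{thm:unique}
Let $a$ be admissible and $\CE(E)=\infty$. If $f\in L^2(B^2)$ and
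$\CR_\theta^af=0$ for all $\theta\in E$, then $f=0$.
\end{thm}

\begin{proof}
By Lemma \ref{lem:moments},
$|F_k(f;\theta)|\le c_k\|f\|_2\dist(\theta,E)^\sigma$. Thus
$\int\log|F_k|\,d\theta=-\infty$, and \eqref{eq:jensen} shows that $F_k=0$ for
every $k$.
\end{proof}

\subsection{Reconstruction algorithm}

Let $U_k$ be the Chebyshev polynomial of the second kind and $\Pi_n$ the space
of polynomials of degree at most $n$ in one variable. For each $n\ge1$ let
$E_n=\{\theta_{0,n},\ldots,\theta_{n,n}\}$ be a set of views.

\begin{algo}\label{algo}
For $0\le\nu,k\le n$ and $\theta=\theta_{\nu,n}$ let
$\Psi_{\nu,k}(\xb)=e^{-\alpha_\theta(\xb)}U_k(\xb\cdot e_\theta^\perp)$. Define
$\CA_n^af=\sum_{\nu,k}c_{\nu,k}\Psi_{\nu,k}$, where $(c_{\nu,k})$ is any solution of
$$
 \sum_{\nu',k'}c_{\nu',k'}\int_{B^2}\Psi_{\nu',k'}\Psi_{\nu,k}\,d\xb
  =\int_{-1}^1\CR^a_{\theta_{\nu,n}}(f;t)\,U_k(t)\,dt,\qquad 0\le\nu,k\le n .
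$$
\end{algo}

The right hand side equals $\int f\Psi_{\nu,k}\,d\xb$. Hence the system is
solvable, and $\CA_n^af$ is the orthogonal projection of $f$ onto the span of the
$\Psi_{\nu,k}$. If $a=0$ and no two views are parallel, this span consists of all
polynomials of degree at most $n$, and $\CA_n^0f$ is the partial sum
$S_n^{1/2}f$ of \cite{XTH}.

\begin{thm}\label{thm:converge}
Let $a$ be admissible. If $\CE(E_n)\to\infty$, then $\|\CA_n^af-f\|_2\to0$ for
every $f\in L^2(B^2)$.
\end{thm}

\begin{proof}
Assume $\|f\|_2\le1$ and let $g_n=f-\CA_n^af$. Then $\|g_n\|_2\le1$, and
$\CR_\theta^ag_n$ is orthogonal to $\Pi_n$ for $\theta\in E_n$. By
\eqref{eq:adm}, the $L^2$ modulus of continuity of $h_\theta$ is $O(s^\sigma)$
uniformly in $\theta$, and $\Re h_\theta$ is bounded. By Jackson's theorem,
$e^{h_\theta(t)}t^k$ is within $c_kn^{-\sigma}$ of $\Pi_n$ in $L^2(-1,1)$. Thus
$|F_k(g_n;\theta)|\le c_kn^{-\sigma}$ on $E_n$, and Lemma \ref{lem:moments} gives
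$$
 |F_k(g_n;\theta)|\le c_k\big(n^{-1}+\dist(\theta,E_n)\big)^\sigma,\qquad\theta\in\TT .
$$
The set $E_n$ has at most $n+1$ gaps, of lengths $\ell_j$. Since
$\log(1+s)\le\sqrt s$,
$$
 \int_\TT\log\Big(1+\frac1{n\dist(\theta,E_n)}\Big)d\theta
   \le c\sum_j\sqrt{\ell_j/n}\le c .
$$
Consequently $\int\log|F_k(g_n;\theta)|\,d\theta\le c_k-\sigma\CE(E_n)\to-\infty$.
By \eqref{eq:jensen}, the holomorphic extension of $F_k(g_n;\cdot)$ tends to zero
at each point $|\zeta|<1$. Its value at $\zeta$ is a bounded linear functional of
$g_n$. Hence every weak limit point $g$ of $(g_n)$ has $F_k(g;\cdot)=0$ for all
$k$, so that $g=0$. Thus $g_n\to0$ weakly, and
$\|g_n\|_2^2=\langle g_n,f\rangle\to0$.
\end{proof}

The theorem applies, for example, to views equally spaced on the circle, on a
half circle or on any fixed arc, for which $\CE(E_n)$ grows like $\log n$.

\section{Invisible functions on the unit disk}

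Throughout this section $E$ is a nonempty set with $\CE(E)<\infty$. Since
$e_\theta\cdot\nabla\alpha_\theta=-a$, for every smooth $u$ supported in the
interior of $B^2$ we have
\begin{equation}\label{eq:kernel}
 \CR_\theta^a(e_\theta\cdot\nabla u+au;t)=0 .
\end{equation}
We shall solve $e_\theta\cdot\nabla u+au=f$ more and more accurately for all
$\theta\in E$ at once, with $a$ and $f$ independent of $\theta$.

\subsection{Slopes and function spaces}

The set $\ol E$ has length zero, so after a rotation we may assume that
$\pm\pi/2\notin\ol E$. Let $\Sigma=\{\tan\theta:\theta\in\ol E\}$. Fix $T$ with
$\Sigma\subset[1-T,T-1]$, and put
$$
 J=[-T,T],\qquad d(t)=\min\{\dist(t,\Sigma),1/2\}.
$$
Then $\int_J\log(1/d(t))\,dt<\infty$. Choose $1=d_1>d_2>\cdots\to0$ such that the
integral of $\log(1/d)$ over $J\cap\{d<d_m\}$ is at most $2^{-m}$ for $m\ge2$.
Let $\omega(s)=s^m$ for $d_{m+1}\le s<d_m$, and $\omega(0)=0$. Then $\omega$ is
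nondecreasing, and
\begin{equation}\label{eq:omega}
 \omega(s)\le s,\qquad \omega(s)=O(s^m)\ \hbox{ for every $m$},\qquad
 \int_J|\log\omega(d(t))|\,dt<\infty .
\end{equation}

We let the slope $\xi$ be complex. On the rectangle
$Q=\{|\Re\xi|\le T+1,\ |\Im\xi|\le1/2\}$ the function $\kappa=\sqrt{1+\xi^2}$ is
holomorphic and has no zeros. Put
$$
 X=\kappa^{-1}(\partial_x+\xi\partial_y).
$$
For $\xi=\tan\theta$ we have $e_\theta\cdot\nabla=\pm X$, with the sign of
$\cos\theta$. For small $\delta>0$ we remove from $Q$ a thin neighborhood of the
real points that are not close to $\Sigma$:
$$
 \Omega_\delta=Q\setminus\{s+is':\ d(s)>2\delta,\ |s'|<d(s)^2\}.
$$
These compact sets decrease as $\delta$ decreases, they contain $\Sigma$ in their
interior, and
\begin{equation}\label{eq:sep}
 |\xi-t|\ge\delta^2\qquad\hbox{if }\xi\in\Omega_\delta,\ t\in\RR,\ d(t)\ge3\delta .
\end{equation}

To keep track of all derivatives in $\xb$ at once we use the Gevrey norms
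$$
 \|F\|_N=\sum_{\nu\in\NN_0^2}\frac{\max_{B^2}|\partial^\nu F|}{N^{|\nu|}(\nu!)^2},
 \qquad N\ge1 .
$$
From now on a subscript on a norm has this meaning. The norms decrease as $N$
increases. The Leibniz rule and a termwise comparison show that
\begin{equation}\label{eq:gevrey}
\begin{gathered}
 \|FG\|_N\le\|F\|_N\|G\|_N,\qquad
 \|\partial^\nu F\|_{2N}\le c_\nu N^{|\nu|}\|F\|_N,\\
 \|e^{i\kb\cdot\xb}\|_N\le6\quad\hbox{if }|\kb|\le N .
\end{gathered}
\end{equation}
Functions analytic near $B^2$ have $\|F\|_1<\infty$. So do bump functions of
Gevrey order $3/2$, which can be supported in any disk. If $\|F\|_1<\infty$, then
$\|F\|_N\to\max|F|$ as $N\to\infty$.

Let $K$ be a compact set in the interior of $B^2$, and let $\CG_N$ be the Banach
space of functions supported in $K$ with $\|F\|_N<\infty$. Let $\CO_{N,\delta}$
consist of the continuous maps $\Omega_\delta\to\CG_N$ that are holomorphic in
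the interior. We write
$$
 \|H\|_{N,\delta}=\max_{\xi\in\Omega_\delta}\|H(\xi)\|_N,\qquad
 \|H\|_*=\|H\|_{\delta^{-49},\delta},
$$
and we use these norms also for functions that are not supported in $K$.

Fix a polynomial $a_0$ that is positive on $B^2$, and let
$c_0=1/(2\|1/a_0\|_1)$. We call a real function $a$ {\it $\delta$-regular} if
$\|a-a_0\|_{\delta^{-48}}\le c_0$. Then $a\ge a_0/2$, and by the Neumann series
$\|a\|_N$ and $\|1/a\|_N$ are bounded by a constant for $N\ge\delta^{-48}$.

Finally, fix an integer $M\ge30$ and let $P=18M$. The constants $c$, and the
meaning of ``$\delta$ is small'', may depend on $E$, $T$, $\omega$, $a_0$ and
$M$, but on nothing else.

\subsection{Cauchy integrals over the gaps}

For an integrable $\rho:J\to\CG_N$ we write
$$
 \CC\rho(\xi)=\int_J\frac{\rho(t)}{\xi-t}\,dt .
$$
Since $|\xi-t|\ge d(t)$ for $\xi\in\Sigma$, the integral converges absolutely on
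$\Sigma$ if $\|\rho(t)\|_N=O(\omega(d(t)))$ near $\Sigma$. The finiteness of the
entropy enters the construction through the following lemma.

\begin{lem}\label{lem:cauchy}
Let $\delta$ be small and $H\in\CO_{N,\delta}$. There is a $\rho:J\to\CG_N$ such
that $H=\CC\rho$ on $\Sigma$,
$$
 \int_J\|\rho(t)\|_N\,dt\le\frac c\delta\|H\|_{N,\delta},\qquad
 \|\rho(t)\|_N\le\frac c\delta\|H\|_{N,\delta}\,\omega(d(t))\quad\hbox{if }d(t)\le\delta .
$$
\end{lem}

\begin{proof}
Let $\omega_\delta(t)=\omega(d(t))$ if $d(t)\le\delta$ and $\omega_\delta(t)=1$
otherwise. By \eqref{eq:omega}, $\int_J|\log\omega_\delta|\,dt\le c$. For
$\zeta\notin J$ define
$$
 O(\zeta)=\exp\bigg\{\frac{\sqrt{\zeta^2-T^2}}\pi\int_J
   \frac{\log\omega_\delta(t)}{\sqrt{T^2-t^2}}\,\frac{dt}{\zeta-t}\bigg\},
$$
where $\sqrt{\zeta^2-T^2}\sim\zeta$ at infinity. This is the outer function of
the complement of $J$ with boundary modulus $\omega_\delta$; that is,
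$\log|O(\zeta)|$ is the integral of $\log\omega_\delta$ against the harmonic
measure at $\zeta$. In particular $|O|\le1$, and the boundary values $O_\pm$ from
above and below satisfy $|O_\pm|=\omega_\delta$ almost everywhere on $J$.

Let $\xi\in\Sigma$. We have $\omega_\delta(t)\le|t-\xi|/\delta$ on $J$. The
harmonic extension of $\log|t-\xi|$ is $\log|\zeta-\xi|$ minus the Green function
with pole at infinity, so $|O(\zeta)|\le|\zeta-\xi|/\delta$. Thus
$O(\zeta)/(\zeta-\xi)$ is bounded and holomorphic off $J$ and vanishes at
infinity. Cauchy's formula gives
\begin{equation}\label{eq:carleman}
 \frac1{\zeta-\xi}=\frac1{2\pi i\,O(\zeta)}\int_J
   \frac{O_+(t)-O_-(t)}{(t-\xi)(t-\zeta)}\,dt,\qquad\zeta\notin J .
\end{equation}

Next we show that $1/|O|\le c$ at the nonreal points $\zeta=s+is'$ of
$\partial\Omega_\delta$. If $|s'|=1/2$ or $|s|\ge T-1/4$, then $\zeta$ is at
distance at least $1/2$ from the support of $\log\omega_\delta$, and the bound is
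clear. Otherwise $d(s)\ge2\delta$ and $|s'|\le d(s)^2$. The segment from $s$ to
$\zeta$ is then at distance at least $d(s)/2$ from that support and at least
$1/4$ from $\pm T$. Hence $|(\log O)'|\le c\,d(s)^{-2}$ on the segment. Since
$|O_\pm(s)|=1$, we obtain $\big|\log|O(\zeta)|\big|\le c$.

The boundary $\partial\Omega_\delta$ consists of $O(1/\delta)$ vertical segments
of length $8\delta^2$ centered on the real axis, and of Lipschitz arcs of bounded
total length on which $|\Im\zeta|\ge4\delta^2$. Therefore
\begin{equation}\label{eq:double}
 \int_{\partial\Omega_\delta}\int_J\frac{dt\,|d\zeta|}{|t-\zeta|}
 \le c\int_{\partial\Omega_\delta}\log\frac1{|\Im\zeta|}\,|d\zeta|\le\frac c\delta .
\end{equation}
Insert \eqref{eq:carleman} into Cauchy's formula for $H(\xi)$ on
$\Omega_\delta$. By \eqref{eq:double} and the boundedness of $O_\pm(t)/(t-\xi)$,
Fubini's theorem applies and gives $H=\CC\rho$ on $\Sigma$, where
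$$
 \rho(t)=\frac{O_+(t)-O_-(t)}{4\pi^2}\int_{\partial\Omega_\delta}
   \frac{H(\zeta)}{O(\zeta)(t-\zeta)}\,d\zeta .
$$
The first estimate follows from \eqref{eq:double}. The second holds because
$|t-\zeta|\ge\delta$ if $d(t)\le\delta$ and $\zeta\in\partial\Omega_\delta$.
\end{proof}

Each slope corresponds to two opposite views, and so to two errors. The
positivity of $a$ allows us to reduce them to one.

\begin{lem}\label{lem:parity}
Let $\delta$ be small, let $a$ be $\delta$-regular, and let
$H^+,H^-\in\CO_{\delta^{-49},\delta}$ satisfy $\|H^\pm\|_*\le\varepsilon$. There
are $Y\in\CO_{\delta^{-49},\delta}$ and $\rho:J\to\CG_{\delta^{-50}}$ such that
$$
 H^\pm=(a\pm X)Y\pm\kappa\,\CC\rho\qquad\hbox{for }\xi\in\Sigma,
$$
$\|Y\|_*\le c\varepsilon$,
$\int_J\|\rho\|_{\delta^{-50}}\,dt\le c\delta^{-50}\varepsilon$, and
$\|\rho(t)\|_{\delta^{-50}}\le c\delta^{-50}\varepsilon\,\omega(d(t))$ if
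$d(t)\le\delta$.
\end{lem}

\begin{proof}
Let $Y=(H^++H^-)/(2a)$. Then $H^\pm-(a\pm X)Y=\pm\kappa H$, where
$\kappa H=\frac12(H^+-H^-)-XY$. By \eqref{eq:gevrey},
$\|H\|_{\delta^{-50},\delta}\le c\delta^{-49}\varepsilon$. Apply
Lemma \ref{lem:cauchy} to $H$.
\end{proof}

\subsection{Approximate solutions}

A rapidly oscillating wave is almost invisible if its frequency is not
perpendicular to any of the views. The next lemma makes this precise.

\begin{lem}\label{lem:wave}
Let $\delta$ be small, $1\le N\le\delta^{-48}$ and $\|a-a_0\|_N\le c_0$. Let
$\kb=(k_1,k_2)\in\RR^2$ satisfy
\begin{equation}\label{eq:nonres}
 |\kb|\le\delta^{-49},\qquad |k_1+\xi k_2|\ge N/\delta\quad\hbox{on }\Omega_\delta .
\end{equation}
For $A\in\CO_{N,\delta}$ and either sign there are
$v,r\in\CO_{\delta^{-49},\delta}$ such that
$$
 (a\pm X)v=Ae^{i\kb\cdot\xb}+r,\qquad
 \|v\|_*\le c\delta\|A\|_{N,\delta},\qquad\|r\|_*\le c\delta^P\|A\|_{N,\delta}.
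$$
\end{lem}

\begin{proof}
Let $L=a\pm X$ and $q=\pm i(k_1+\xi k_2)/\kappa$, so that
$L(e^{i\kb\cdot\xb}F)=e^{i\kb\cdot\xb}(q+L)F$. The equation is satisfied by
$$
 v=e^{i\kb\cdot\xb}\sum_{j=0}^{P-1}(-1)^jq^{-j-1}L^jA,\qquad
 r=-e^{i\kb\cdot\xb}(-q)^{-P}L^PA .
$$
The function $L^jA$ is a sum of products of derivatives of $a$ and of $A$, of
total order at most $j$. Hence \eqref{eq:gevrey} gives
$\|L^jA\|_{2N,\delta}\le cN^j\|A\|_{N,\delta}$ for $j\le P$. The estimates follow
since $|q|^{-1}\le c\delta/N$.
\end{proof}

Let $N=\delta^{-50}$. We say that $f\in\CG_N$ is an {\it approximate solution of
order $M$ at scale $\delta$} for $a$ if there are $u^+,u^-\in\CO_{N,\delta}$ and
$\rho:J\to\CG_N$ such that
\begin{equation}\label{eq:approx}
 (a\pm X)u^\pm=f\pm\kappa\,\CC\rho\qquad\hbox{for }\xi\in\Sigma,
\end{equation}
and
\begin{equation}\label{eq:bounds}
\begin{gathered}
 \|u^\pm\|_{N,\delta}\le1-\delta,\qquad\int_J\|\rho(t)\|_N\,dt\le\delta^{15M},\\
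 \|\rho(t)\|_N\le(1-\delta)\,\omega(d(t))\quad\hbox{if }d(t)\le\delta .
\end{gathered}
\end{equation}

\begin{lem}\label{lem:seed}
Let $\delta$ be small and let $a$ be $\delta$-regular. If $\chi$ is supported in
$K$ and $\|\chi\|_{\delta^{-48}}\le2$, then $\chi\exp(i\delta^{-49}x)$ is an
approximate solution of order $M$ at scale $\delta$ for $a$.
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:wave} with $N=\delta^{-48}$, $\kb=(\delta^{-49},0)$ and
$A=\chi$ to get $v^\pm$ and $r^\pm$. Then apply Lemma \ref{lem:parity} to
$H^\pm=r^\pm$, with $\varepsilon=c\delta^{18M}$. The functions $u^\pm=v^\pm-Y$
satisfy \eqref{eq:approx} and $\|u^\pm\|_*\le c\delta$. The bounds on $\rho$ hold
because $18M-50>15M$.
\end{proof}

\subsection{Correction by pairs of waves}

We now define the perturbation of the attenuation. Put
$$
 \lambda=\delta^{-47},\qquad S=\delta^{-5},\qquad h=\delta^6,\qquad\gamma=\delta^{9M}.
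$$
Let $\eta$ be the indicator function of $\{t:d(t)\ge4\delta,\ |t|\le T+3/2\}$,
mollified at scale $\delta$. Then $\eta=1$ on $\{d\ge5\delta,\ |t|\le T+1\}$, its
support lies in $\{d\ge3\delta,\ |t|\le T+2\}$, and
$|\eta^{(j)}|\le c\delta^{-j}$ for $j\le P$. Define
\begin{equation}\label{eq:b}
 W_t(\xb)=\exp\{i\lambda(y-tx)+iSt^2\},\qquad
 b_{\delta,M}=\gamma\sum_{t\in h\ZZ}\eta(t)\big(W_t+\ol{W_t}\big).
\end{equation}
The function $b_{\delta,M}$ is real. The sum has $O(\delta^{-6})$ terms, so for
small $\delta$
\begin{equation}\label{eq:bnorm}
 \|b_{\delta,M}\|_{\delta^{-48}}\le c\delta^{9M-6}\le\delta^M .
\end{equation}
Note that $b_{\delta,M}$ depends neither on $K$ nor on the solution to be
corrected. The phase $St^2$ will suppress the unwanted interactions caused by
the conjugate waves, which must be present for $b_{\delta,M}$ to be real.

\begin{prop}\label{prop:step}
Let $\delta$ be small, $\delta_*=\delta^{4/5}$ and $b=b_{\delta,M}$. Assume that
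$a$ is $\delta_*$-regular and $a+b$ is $\delta$-regular. If $f$ is an approximate
solution of order $M$ at scale $\delta_*$ for $a$, then there is a
$g\in\CG_{\delta^{-50}}$ with $\|g\|_{\delta^{-50}}\le\delta^M$ such that $f+g$
is an approximate solution of order $M+1$ at scale $\delta$ for $a+b$.
\end{prop}

\begin{proof}
Let $u^\pm$ and $\rho$ belong to $f$. They are controlled in the norm with
$N=\delta_*^{-50}=\delta^{-40}$, and $\int\|\rho\|_N\,dt\le\delta^{12M}$. All
estimates below are uniform in $\xi\in\Omega_\delta$, and sums over $t$ and $t'$
run over $h\ZZ$. We use twice the Euler--Maclaurin estimate
\begin{equation}\label{eq:EM}
 \Big\|h\sum_tF(t)-\int_\RR F(t)\,dt\Big\|\le c\,h^P\int_\RR\|F^{(P)}(t)\|\,dt,
\end{equation}
valid for smooth compactly supported $F$ with values in a Banach space.

\smallskip\noindent
{\it Step 1: the error as a finite sum.}
Write $\rho=\rho_0+\rho_1$, where $\rho_0$ is the restriction of $\rho$ to
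$\{d<6\delta\}$, and extend $\rho_1$ by zero outside $J$. Fix
$\vartheta\in C_c^\infty(-1,1)$ with integral one and with vanishing moments of
orders $1,\ldots,P-1$. Let $\beta$ be the convolution of $\rho_1$ with
$\delta^{-3}\vartheta(\delta^{-3}t)$. Then $\beta$ is supported in
$\{d\ge5\delta,\ |t|\le T+1\}$, where $\eta=1$, and
\begin{equation}\label{eq:beta}
 \|\beta^{(j)}(t)\|_N\le c\delta^{12M-3-3j},\qquad 0\le j\le P .
\end{equation}
By Taylor's formula and \eqref{eq:sep}, replacing $\rho_1$ by $\beta$ changes the
Cauchy integral over $\RR$ by at most $c\delta^{12M}\delta^{3P}\delta^{-2P-2}$.
By \eqref{eq:EM}, replacing the integral of $\beta(t)/(\xi-t)$ by its Riemann
sum changes it by at most $c\delta^{6P}\delta^{12M-5-3P}$. Hence
\begin{equation}\label{eq:D}
 \|\kappa\,\CC\rho_1-D\|_*\le c\delta^P,\qquad
 D:=\kappa h\sum_t\frac{\beta(t)}{\xi-t}.
\end{equation}

\smallskip\noindent
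{\it Step 2: the interaction.}
Define
$$
 g=\frac{i\lambda h}\gamma\sum_t\beta(t)\ol{W_t},\qquad
 \psi=\frac{\gamma\kappa}{i\lambda}\sum_t\frac{\eta(t)}{\xi-t}\big(W_t-\ol{W_t}\big).
$$
The function $g$ does not depend on $\xi$. Since
$XW_t=i\lambda\kappa^{-1}(\xi-t)W_t$, we have $X\psi=b$. Moreover
$\|\psi\|_*\le c\gamma$, and
$$
 \psi g=\kappa h\sum_{t,t'}\frac{\beta(t)\eta(t')}{\xi-t'}
   \big(W_{t'}\ol{W_t}-\ol{W_{t'}}\,\ol{W_t}\big)=D+G+Z .
$$
Here $D$ comes from the terms $W_{t'}\ol{W_t}$ with $t'=t$. The part $Z$ consists
of the terms $\ol{W_{t'}}\,\ol{W_t}$ whose midpoint $\tau=(t+t')/2$ satisfies
$d(\tau)<3\delta$, and $G$ consists of all the other terms.

We claim that $Z$ is negligible. Since $t^2+t'^2=2\tau^2+2(t-\tau)^2$,
$$
 Z=-\kappa\sum_{\tau\in\frac h2\ZZ,\ d(\tau)<3\delta}
  e^{-2i\lambda(y-\tau x)-2iS\tau^2}\;h\sum_tF_\tau(t)e^{-2iS(t-\tau)^2},
$$
where $F_\tau(t)=\beta(t)\eta(2\tau-t)/(\xi-2\tau+t)$. By \eqref{eq:sep} and
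\eqref{eq:beta}, $\|F_\tau^{(j)}\|_N\le c\delta^{12M-5-3j}$ for $j\le P$, and
$2\delta\le|t-\tau|\le c$ on the support of $F_\tau$. By \eqref{eq:EM}, the inner
sum, with its factor $h$, differs from the corresponding integral by at most
$c(hS)^P\delta^{12M-5}=c\delta^{P+12M-5}$. In the integral we integrate by parts
$P$ times. Each time we divide by $4iS(t-\tau)$ and differentiate once, which
gains the factor $c(S\delta)^{-1}\delta^{-3}=c\delta$. So the integral obeys the
same bound. There are $O(\delta^{-6})$ values of $\tau$, and therefore
\begin{equation}\label{eq:Z}
 \|Z\|_*\le c\delta^P .
\end{equation}

\smallskip\noindent
{\it Step 3: removal of the oscillating terms.}
Each of $g$, $bu^\pm$ and $G$ is a finite sum of waves $Ae^{i\kb\cdot\xb}$ with
$A\in\CO_{N,\delta}$. The sums of the norms $\|A\|_{N,\delta}$ are at most
$$
 c\delta^{3M-50},\qquad c\delta^{9M-6},\qquad c\delta^{12M-11},
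$$
respectively. All frequencies satisfy \eqref{eq:nonres}. Indeed,
$|\kb|\le c\lambda$. For $g$ and $bu^\pm$ we have
$|k_1+\xi k_2|=\lambda|\xi-t|$ with $d(t)\ge3\delta$, and for the terms
$\ol{W_{t'}}\,\ol{W_t}$ of $G$ we have $|k_1+\xi k_2|=2\lambda|\xi-\tau|$ with
$d(\tau)\ge3\delta$. Both are at least $\delta^{-45}$ by \eqref{eq:sep}. For the
terms $W_{t'}\ol{W_t}$ of $G$ we have $k_2=0$ and
$|k_1|\ge\lambda h=\delta^{-41}=N/\delta$.

Fix a sign, and apply Lemma \ref{lem:wave} to each wave. We obtain $v,w,r_1,r_2$,
depending on the sign, such that
$$
 (a\pm X)v=g+r_1,\qquad(a\pm X)w=\pm G-bu^\pm+r_2,
$$
$$
 \|v\|_*\le c\delta^{3M-50},\qquad\|w\|_*\le c\delta^{9M-6},\qquad
 \|r_1\|_*+\|r_2\|_*\le c\delta^P .
$$
Put $\wt u^\pm=u^\pm+v\mp\psi v+w$. From $X\psi=b$ it follows that
$$
 (a\pm X)(\mp\psi v)=-bv\mp\psi(g+r_1).
$$
Using \eqref{eq:approx} and $\psi g=D+G+Z$, we find that for $\xi\in\Sigma$
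\begin{equation}\label{eq:new}
 (a+b\pm X)\wt u^\pm=f+g\pm\kappa\,\CC\rho_0+H^\pm,
\end{equation}
where
$$
 H^\pm=\pm(\kappa\,\CC\rho_1-D-Z)+(1\mp\psi)r_1+r_2+b(w\mp\psi v).
$$
This formula defines an element of $\CO_{\delta^{-49},\delta}$. By
\eqref{eq:bnorm}, \eqref{eq:D} and \eqref{eq:Z},
$$
 \|H^\pm\|_*\le c\delta^{18M}+c\delta^{9M-6}\big(\delta^{9M-6}+\delta^{12M-50}\big)
 \le c\delta^{18M-12}.
$$

\smallskip\noindent
{\it Step 4: the new error.}
Lemma \ref{lem:parity}, applied with $a+b$, gives
$H^\pm=(a+b\pm X)Y\pm\kappa\,\CC\rho_2$ on $\Sigma$. By \eqref{eq:new}, the
equation \eqref{eq:approx} holds for $a+b$ and $f+g$ with the functions
$\wt u^\pm-Y$ and the density $\rho_0+\rho_2$. It remains to check
\eqref{eq:bounds}. Recall that $M\ge30$, and that $6\delta\le\delta_*$ for small
$\delta$. First,
$$
 \|\wt u^\pm-Y\|_{\delta^{-50},\delta}\le1-\delta_*+c\delta^{3M-50}\le1-\delta .
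$$
Second, by \eqref{eq:omega} and since $18M-62>15(M+1)$,
$$
 \int_J\|\rho_0+\rho_2\|_{\delta^{-50}}\,dt
   \le2T\omega(6\delta)+c\delta^{18M-62}\le\delta^{15(M+1)} .
$$
Third, for $d(t)\le\delta$,
$$
 \|\rho_0(t)+\rho_2(t)\|_{\delta^{-50}}
  \le\big(1-\delta_*+c\delta^{18M-62}\big)\omega(d(t))\le(1-\delta)\,\omega(d(t)).
$$
Finally, $\|g\|_{\delta^{-50}}\le c\delta^{3M-50}\le\delta^M$.
\end{proof}

\subsection{Construction of the attenuation and the sources}

We iterate Proposition \ref{prop:step}, letting the order increase slowly.

\begin{thm}\label{thm:invisible}
Let $\CE(E)<\infty$. Let $a_*\in C^\infty(B^2)$ be nonnegative, $m\in\NN$ and
$\varepsilon>0$. There is a positive $a\in C^\infty(B^2)$ with
$\|a-a_*\|_{C^m(B^2)}<\varepsilon$ that has the following property. Every open
disk in $B^2$ contains the support of a real $f\in C^\infty(\RR^2)$, $f\ne0$,
such that
$$
 \CR_\theta^a(f;t)=0\qquad\hbox{for all }\theta\in E\hbox{ and all }t .
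$$
\end{thm}

\begin{proof}
Choose the positive polynomial $a_0$ within $\varepsilon/2$ of $a_*$ in
$C^m(B^2)$. For $M\ge30$ let $\Delta(M)>0$ be such that Lemma \ref{lem:seed},
\eqref{eq:bnorm} and Proposition \ref{prop:step} hold for $\delta\le\Delta(M)$.
Let $M_0=50m+30$ and $\delta_0\le\Delta(M_0)$, and define
$$
 \delta_{n+1}=\delta_n^{5/4},\qquad
 M_{n+1}=\begin{cases}M_n+1,&\hbox{if }\delta_{n+1}\le\Delta(M_n+1),\\
  M_n,&\hbox{otherwise}.\end{cases}
$$
Then $\delta_n\le\Delta(M_n)$ for all $n$, and $M_n\to\infty$. Take $\delta_0$ so
small that $\sum\delta_n\le\min\{c_0,1/2\}$. Put
$$
 a_{n+1}=a_n+b_{\delta_{n+1},M_n}.
$$
By \eqref{eq:bnorm}, each $a_n$ is $\delta_n$-regular, and
\begin{equation}\label{eq:smooth}
 \max_{B^2}|\partial^\nu(a_{n+1}-a_n)|\le(\nu!)^2\,\delta_{n+1}^{M_n-50|\nu|}.
\end{equation}
Hence $a_n$ converges in $C^\infty(B^2)$ to a real function $a\ge a_0/2$. If
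$\delta_0$ is small enough, then $\|a-a_0\|_{C^m(B^2)}<\varepsilon/2$.

Given an open disk in $B^2$, choose $\chi$ with compact support $K$ in it, such
that $\max|\chi|=1$ and $\|\chi\|_1<\infty$. Choose $n_0$ with
$\|\chi\|_{\delta_{n_0}^{-48}}\le2$. By Lemma \ref{lem:seed},
$f_{n_0}=\chi\exp(i\delta_{n_0}^{-49}x)$ is an approximate solution of order
$M_{n_0}$ at scale $\delta_{n_0}$ for $a_{n_0}$. An approximate solution of order
$M+1$ is also one of order $M$. Thus Proposition \ref{prop:step} yields, for all
$n\ge n_0$, approximate solutions $f_n$ of order $M_n$ at scale $\delta_n$ for
$a_n$, and $f_{n+1}-f_n$ obeys the bound in \eqref{eq:smooth}. So $f_n$ converges
in $C^\infty$ to a function $f$ supported in $K$, and
$\max|f|\ge1-\sum\delta_n\ge1/2$.

Let $\theta\in E$ and $\xi=\tan\theta$, and let $\rho_n$ be the density that
belongs to $f_n$. By \eqref{eq:kernel} and \eqref{eq:approx}, with the sign of
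$\cos\theta$,
$$
 \CR_\theta^{a_n}\big(f_n\pm\kappa\,\CC\rho_n(\xi);t\big)=0 .
$$
By \eqref{eq:bounds} and \eqref{eq:omega},
$$
 \max_{B^2}|\CC\rho_n(\xi)|\le\delta_n^{15M_n-1}
   +2T\sup_{0<s\le\delta_n}\frac{\omega(s)}s\longrightarrow0 .
$$
Letting $n\to\infty$ gives $\CR_\theta^a(f;t)=0$. Since $a$ is real, the real and
imaginary parts of $f$ are both invisible, and one of them is not zero.
\end{proof}

In particular, the invisible sources form an infinite dimensional space. Adding
a large constant to one of them gives two different positive sources with the
same views in $E$.

\section{Characterization of the sets of views}

The results of the two preceding sections combine into the following theorem.

\begin{thm}\label{thm:main}
For a nonempty set $E\subset\TT$ the following are equivalent.
\begin{enumerate}
\item[(i)] $\CE(E)=\infty$.
\item[(ii)] For every admissible $a$, the views $\CR_\theta^af$, $\theta\in E$,
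determine every $f\in L^2(B^2)$.
\item[(iii)] For every positive $a\in C^\infty(B^2)$, these views determine every
smooth $f$ supported in the interior of $B^2$.
\end{enumerate}
If $E=\{\theta_0,\theta_1,\ldots\}$ and $E_n=\{\theta_0,\ldots,\theta_n\}$, then
they are also equivalent to
\begin{enumerate}
\item[(iv)] $\CA_n^af\to f$ in $L^2(B^2)$ for every admissible $a$ and every
$f\in L^2(B^2)$.
\end{enumerate}
\end{thm}

\begin{proof}
Theorem \ref{thm:unique} shows that (i) implies (ii), which contains (iii).
Theorem \ref{thm:invisible} shows that (iii) implies (i). By monotone
convergence $\CE(E_n)\to\CE(E)$, so (i) implies (iv) by
Theorem \ref{thm:converge}. Finally, (iv) implies (ii), since $\CA_n^af$ depends
only on the views in $E$.
\end{proof}

Thus, if any method recovers all sources under all smooth attenuations from a
given sequence of views, then Algorithm \ref{algo} does so as well.

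As an example, let $\theta_\nu=(\log(\nu+3))^{-p}$ with $p>0$. The gaps are of
order $\nu^{-1}(\log\nu)^{-p-1}$, so the entropy is finite exactly when
$\sum\nu^{-1}(\log\nu)^{-p}<\infty$. Hence these views always suffice if $p\le1$,
and do not if $p>1$. Every set of upper box dimension less than one has finite
entropy; this includes $\{1/\nu\}$ and the ternary Cantor set.

Theorem \ref{thm:main} concerns the class of all smooth attenuations, and a
particular attenuation may require fewer views. Suppose that $a$ is real and
analytic near $B^2$, for instance constant. Then $\CR_\theta^af=0$ if and only if
$$
 \int_{B^2}f(\xb)\,(\xb\cdot e_\theta^\perp)^k\exp\Big\{\int_0^{\xb\cdot e_\theta}
  a\big((\xb\cdot e_\theta^\perp)e_\theta^\perp+se_\theta\big)\,ds\Big\}\,d\xb=0,
  \qquad k\ge0 .
$$
These integrals are analytic in $\theta$. If they vanish on an infinite set, they
vanish identically, and then $f=0$ by Theorem \ref{thm:unique}. Consequently, for
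an infinite set of finite entropy, the attenuations for which uniqueness holds
and those for which it fails are both dense among the smooth positive functions
on $B^2$.

\end{document}
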